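\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Wcb}{W_{\rm CB}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Existence of Penta--Hepta Defects\\ in the Swift--Hohenberg Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
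\maketitle

\begin{abstract}
The generic defect of a hexagonal pattern is the penta--hepta defect, an edge dislocation whose Burgers vector is a shortest lattice vector. It is well known from experiments, simulations and formal asymptotics.

We prove that the quadratic--cubic Swift--Hohenberg equation on the whole plane has a steady state with a single such defect. This holds for an open set of parameters near onset, around the curve on which hexagons and the uniform state have equal energy. The solution is a local minimiser of the energy. At infinity it approaches the stress-free hexagonal pattern, displaced by the Volterra field of linear elasticity and by a corrector of finite energy.

We also obtain isolated edge dislocations in the phase field crystal model and in the degenerate three-mode amplitude equations.
\end{abstract}

\section{Introduction}

Hexagonal patterns in convection, chemical reactions and two-dimensional crystals are rarely perfect. Their most common imperfection is the \emph{penta--hepta defect}. It is a point around which two of the three constituent plane waves have winding numbers $+1$ and $-1$, while the third has none \cite{Bod91,Cil90}. In the language of crystals it is an edge dislocation with a shortest Burgers vector.

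The standard model for such patterns is the Swift--Hohenberg equation, whose steady states solve
\begin{equation}\label{eq:SH}
 -(1+\Delta)^2u+\mu u+\nu u^2-u^3=0\qquad\text{in }\R^2 .
\end{equation}
Up to an additive constant, these are also steady states of the phase field crystal model \cite{EG04}, which was introduced to simulate elasticity and dislocations. We ask whether \eqref{eq:SH} has a solution with one isolated dislocation.

Pismen and Nepomnyashchy \cite{PN93} computed the far field of the defect formally from amplitude equations. Its core and motion have been studied numerically, see \cite{SAKR21,Tsi95}. Rigorous results concern other objects. Haragus and Scheel constructed grain boundaries between stripes \cite{HS12b}, and dislocations in a strip for an anisotropic equation \cite{HS12a}. Scheel and Wu \cite{SW24} treated stripes deformed by a weak impurity. Computer-assisted proofs give grain boundaries on a torus \cite{MCL} and localised hexagonal patches in the plane \cite{XWX26}. Lam and Scheel \cite{LS26}, who consider $\nu=0$, note that the existence of point defects in the plane has not been established. For hexagons we know of no existence proof even at the level of the amplitude equations.

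For atomistic models, Hudson and Ortner \cite{HO14} proved the existence of an anti-plane screw dislocation. The far-field theory of \cite{BBO19,BHO22,EOS16} takes the existence of an equilibrium as a hypothesis.

In this paper we construct a stable penta--hepta defect for \eqref{eq:SH} whenever $\nu\ne0$ is small and $\mu/\nu^2$ is close to $-8/135$ (Theorem~\ref{thm:main}). To leading order, this is the ratio at which hexagons and the zero solution have the same energy. Two features of the problem shape the proof.

(1) There is no known profile to perturb. The amplitude equations differentiate each amplitude in one direction only, and they have no reduction to an ODE for a vortex. We therefore minimise a renormalised energy and prove that its near-minimisers are bounded up to translation (Theorem~\ref{thm:amp}). Neither uniqueness nor nondegeneracy of the core is needed.

(2) Equation \eqref{eq:SH} is isotropic, so a whole circle of wave vectors is critical. The core could fill with a second crystal of another orientation, and compactness would then fail. Near the coexistence curve we exclude this by writing the potential as a sum of squares, see \eqref{eq:sos}.

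Several tools are borrowed. The splitting into a far-field predictor and a corrector is that of \cite{EOS16,HO14}. As in \cite{BBO19}, we add an explicit correction to the linear elastic predictor so that its residual decays faster, and we use crystal symmetry to identify tensors. Bounding the potential energy by scaling, and then isolating finitely many bad discs, comes from Ginzburg--Landau theory \cite{BBH,Str94}. The comparison of self-energies is Frank's rule \cite{HL}, cf.\ \cite{DGP12}. We pass from the limit problem to local minimisers in the spirit of Kohn and Sternberg \cite{KS89}.

\medskip\noindent{\bf Outline:} Section~\ref{sec:main} introduces the perfect crystal, the predictor and the amplitude energy, and states the results. Section~\ref{sec:pfc} applies them to phase field crystals. We conclude in Section~\ref{sec:concl} and give the proofs in Section~\ref{sec:proofs}.

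\section{Main results}\label{sec:main}

\subsection{The perfect crystal and the far-field predictor}

Since $(u,\nu)\mapsto(-u,-\nu)$ is a symmetry, we take $\nu>0$. We write
\[
 \nu=\tfrac{45}{2}\eps,\qquad \mu=-4\eps^2\big(\tfrac{15}{2}+\eta\big),\qquad \lambda=(\eps,\eta),
\]
so that $\mu/\nu^2=-\frac{8}{135}(1+\frac{2\eta}{15})$. Then $2\eps\,u(\eps x)$ solves \eqref{eq:SH} if and only if
\begin{equation}\label{eq:scaled}
 P^2u+f'(u)=0,\qquad P=\frac{1+\eps^2\Delta}{2\eps},\qquad
 f(u)=\tfrac12\big(\tfrac{15}{2}+\eta\big)u^2-\tfrac{15}{4}u^3+\tfrac14u^4 .
\end{equation}
We work with \eqref{eq:scaled} from now on.

Fix unit vectors $k_1,k_2,k_3$ with sum zero. Indices are taken modulo $3$, and $\partial_j$ always means $k_j\cdot\nabla$. Let
\[
 \Lambda=\{z\in\R^2: k_j\cdot z\in2\pi\Z\text{ for all }j\},\qquad \Lambda^*=\Z k_1+\Z k_2 .
\]
The Burgers vector $b$ is any shortest nonzero vector of $\Lambda$. Thus $|b|=4\pi/\sqrt3$, and the winding numbers $k_j\cdot b/2\pi$ are a permutation of $(1,-1,0)$.

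We write $\|\cdot\|$ for the norm of $L^2(\R^2)$, $D_r(a)$ for a disc, and $\nabla^sz$ for a symmetric gradient. Let $\zeta$ be smooth, radial and nonincreasing, with $\zeta=1$ on $D_1(0)$ and $\zeta=0$ outside $D_2(0)$. Set $\zeta_R=\zeta(\cdot/R)$ and $\chi=1-\zeta$, and let $\Pi_M$ be the Fourier multiplier with symbol $\zeta_M$.

The first result describes the homogeneously strained crystal.

\begin{proposition}\label{prop:crystal}
For $\lambda$ and $F\in\R^{2\times2}$ near zero there is an even $\Lambda$-periodic function
\[
 U(y;F)=2\sum_j\alpha_j\cos(k_j\cdot y)+\eps^2V(y)
\]
such that $U(x/\eps+Fx;F)$ solves \eqref{eq:scaled} when $\eps>0$. The numbers $\alpha_j$, the function $V$ and the mean value $\Wcb(F)$ of $\frac12(Pu)^2+f(u)$ on this solution are smooth in $(F,\lambda)$, also at $\eps=0$. There is a smooth function $\kappa(\lambda)$ with $\kappa(0)=0$ and $D\Wcb(\kappa I)=0$. Put
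\[
 U_0=U(\cdot\,;\kappa I),\qquad U_1=\partial_FU(\cdot\,;\kappa I),\qquad Q_\lambda(F)=\tfrac12D^2\Wcb(\kappa I)[F,F].
\]
At $\lambda=0$ we have $U_0=2\sum_j\cos(k_j\cdot y)$, $U_1=0$, and
\[
 Q_0(F)=\sum_j(k_j\cdot Fk_j)^2=\tfrac38(\operatorname{tr}F)^2+\tfrac34|\operatorname{sym}F|^2 .
\]
\end{proposition}

We use $Q_\lambda$ also for the associated bilinear form. It is positive on rank-one matrices. Hence, by the Fourier transform, there is a unique matrix field $\beta_b^\lambda$, homogeneous of degree $-1$, with
\[
 \operatorname{curl}\beta_b^\lambda=b\,\delta_{x=0},\qquad \operatorname{div}DQ_\lambda(\beta_b^\lambda)=0
\]
as distributions on $\R^2$. It is smooth away from $0$, linear in $b$, and continuous in $\lambda$ in every $C^k(S^1)$. Its primitive $w_b^\lambda$, normalised to vanish at $(1,0)$, is the \emph{Volterra displacement}. It is well defined modulo $\Lambda$. We omit the superscript when $\lambda=0$. Set $K_\lambda=\int_{S^1}Q_\lambda(\beta_b^\lambda)$. The form $Q_0$ is isotropic with both Lam\'e constants equal to $3/4$, so the classical formula \cite{HL} gives
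\begin{equation}\label{eq:K}
 \int_{S^1}Q_0(\beta_{b'},\beta_{b''})=\frac{b'\cdot b''}{4\pi}\quad(b',b''\in\R^2),\qquad K_0=\frac{4\pi}{3}.
\end{equation}

Let $\Dc$ be the space of smooth $w:\R^2\to\R^2$ such that $\nabla w$ lies in $L^2$ and has spectrum in $\{|\xi|\le2\}$. Every derivative of $\nabla w$ is then bounded in $L^2\cap L^\infty$ by $C\|\nabla w\|$ and vanishes at infinity. With $1/\eps_*=1/\eps+\kappa$ and $w\in\Dc$, the \emph{predictor} is
\begin{equation}\label{eq:pred}
 u_w=\chi\,\big(U_0(y)+U_1(y):F\big),\qquad y=\frac{x}{\eps_*}+w_b^\lambda+w,\qquad F=\beta_b^\lambda+\nabla w .
\end{equation}
The term with $U_1$ cancels a residual of order $1/|x|$, which would not be square integrable.

\subsection{Dislocations in the amplitude equations}

For $A\in\C^3$, the mean of $f(2\Re\sum_jA_je^{ik_j\cdot y})$ over $y$ at $\eta=0$ is
\[
 W(A)=\tfrac{15}{2}\sum_j|A_j|^2-45\Re(A_1A_2A_3)+\tfrac32\sum_j|A_j|^4+6\sum_{i<j}|A_i|^2|A_j|^2 .
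\]
Expanding the squares shows that
\begin{equation}\label{eq:sos}
 W(A)=\tfrac{15}{2}\sum_j|G_j(A)|^2+\tfrac34\sum_{i<j}\big(|A_i|^2-|A_j|^2\big)^2,\qquad
 G_j(A)=A_j-\overline{A_{j+1}A_{j+2}} .
\end{equation}
The $G_j$ vanish simultaneously only at $0$ and on the torus of points $\Phi(z)=(e^{ik_j\cdot z})_j$, $z\in\R^2/\Lambda$. These are the zeros of $W$. Products in $\C^3$ are componentwise, $\one=(1,1,1)$, and $W(\Phi(z)A)=W(A)$.

Let $X_j$ be the space with norm $(\|g\|^2+\|\partial_jg\|^2)^{1/2}$, and let $X=X_1\times X_2\times X_3$. The admissible amplitudes are
\[
 \Ac=\{A_w+B:\ w\in\Dc,\ B\in X\cap L^4\},\qquad A_w=\chi\,\Phi(w_b+w).
\]
With $e_0(A)=\sum_j|\partial_jA_j|^2+W(A)$, their renormalised energy is
\begin{equation}\label{eq:Eren}
 \Ec(A)=\lim_{R\to\infty}\Big(\int\zeta_R\,e_0(A)-K_0\log R\Big).
\end{equation}
The limit exists by Lemma~\ref{lem:E}.

\begin{theorem}[Amplitude equations]\label{thm:amp}
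\leavevmode
\begin{itemize}
\item[(a)] $\Ec_*=\inf_\Ac\Ec$ is finite.
\item[(b)] There is $C_*$ with the following property. For every $\delta>0$ there are $\gamma,M>0$ such that each $A\in\Ac$ with $\Ec(A)\le\Ec_*+\gamma$ has a translate $A_w+B$ with $w\in\Dc$ and
\begin{equation}\label{eq:tight}
 \|\nabla w\|+\|B\|\le C_*,\qquad \|(1-\Pi_M)B\|\le\delta .
\end{equation}
\item[(c)] Some bounded $A\in\Ac$ minimises the energy under all perturbations in $C_c^\infty$. In particular it solves
\[
 \partial_j^2A_j=\tfrac{15}{2}A_j-\tfrac{45}{2}\overline{A_{j+1}A_{j+2}}+3\big(|A_j|^2+2|A_{j+1}|^2+2|A_{j+2}|^2\big)A_j .
\]
\end{itemize}
\end{theorem}

\subsection{Dislocations in the Swift--Hohenberg equation}

Let $e(u)=\frac12(Pu)^2+f(u)-\Wcb(\kappa I)$ be the energy density relative to the perfect crystal.

\begin{theorem}[Existence of a penta--hepta defect]\label{thm:main}
There are $\lambda_0,r_0>0$ such that, for $\eps>0$ and $|\lambda|<\lambda_0$, equation \eqref{eq:scaled} has a bounded smooth solution
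\[
 u=u_w+v,\qquad w\in\Dc,\quad v\in H^2(\R^2),
\]
with $\|\nabla w\|+\|v\|$ bounded independently of $\lambda$. It has the following properties.
\begin{itemize}
\item[(a)] $u(x)-U_0\big(x/\eps_*+w_b^\lambda(x)+w(x)\big)\to0$ as $|x|\to\infty$.
\item[(b)] $\int\big(e(u+\varphi)-e(u)\big)\ge0$ for all $\varphi\in C_c^\infty(\R^2)$ with $\|\varphi\|\le r_0$. In particular the linearisation $P^2+f''(u)$ is nonnegative.
\item[(c)] $\int\zeta_R\,e(u)-K_\lambda\log R$ converges as $R\to\infty$.
\end{itemize}
\end{theorem}

\begin{remark}
By (a), the pattern is asymptotically a slightly deformed hexagonal lattice, and a large Burgers circuit fails to close by exactly one lattice spacing. This is the sense in which $u$ is a penta--hepta defect. We make no statement about the number of neighbours of the individual spots in the core.
\end{remark}

\begin{remark}
No symmetry is imposed on $u$ or on $\varphi$. Both signs of $\eta$ are allowed, so the hexagons may have slightly lower or slightly higher energy than the zero solution.
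\end{remark}

\begin{proof}[Idea of the proof]
For the amplitude energy, a dilation shows that $\int W$ is bounded on near-minimisers. After a small modification, only boundedly many unit cells carry much energy. On the other cells a rigidity estimate produces a displacement field, so each cluster of bad cells has a Burgers vector. Since $b$ is shortest, splitting it among distant clusters costs unbounded energy. This gives the first bound in \eqref{eq:tight}. By \eqref{eq:sos}, removing high frequencies lowers the energy, which gives the second.

We then minimise the Swift--Hohenberg energy over $u_w+v$ under two constraints: $(\nabla w,v)$ is bounded, and $v$ is small away from the six wave vectors $\pm k_j/\eps$. For small $\lambda$, near-minimisers come from near-minimisers of $\Ec$. By \eqref{eq:tight}, a translation then moves them well inside the constraint set.
\end{proof}

\section{Application to phase field crystals}\label{sec:pfc}

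The phase field crystal equation \cite{EG04} is
\begin{equation}\label{eq:pfc}
 \partial_t\psi=\Delta\big((1+\Delta)^2\psi+r\psi+\psi^3\big).
\end{equation}

\begin{corollary}
For every sufficiently small $r<0$, equation \eqref{eq:pfc} has a steady state on $\R^2$ which is a hexagonal crystal with a single edge dislocation of shortest Burgers vector.
\end{corollary}

\begin{proof}
If $u$ solves \eqref{eq:SH} and $r=-\mu-\nu^2/3$, then $\psi=u-\nu/3$ makes the bracket in \eqref{eq:pfc} constant. For $\eta=0$ this gives $r=-\frac{37}{135}\nu^2$. Apply Theorem~\ref{thm:main}.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that the isotropic Swift--Hohenberg equation supports an isolated, stable edge dislocation in a hexagonal pattern. Its far field and its logarithmic energy are those of linear elasticity, with the elastic constants of the exact periodic solution.

The theorem covers a neighbourhood of the coexistence curve, and $\lambda_0$ is not explicit. The restriction enters mainly through \eqref{eq:sos} in Proposition~\ref{prop:tail}. The rest of the range in which hexagons are stable is not treated here. Neither are stripes, uniqueness of the core, or decay rates for the corrector.

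\section{Proofs}\label{sec:proofs}

\subsection{Auxiliary results}

\begin{proof}[Proof of Proposition~\ref{prop:crystal}]
On the mode $q\in\Lambda^*$, the operator $P$ acts as multiplication by
\[
 p_q(F)=\frac{1-|q+\eps F^Tq|^2}{2\eps}.
\]
For $|q|=1$ this equals $-q\cdot Fq-\frac\eps2|F^Tq|^2$. For $|q|\ne1$ we have $|\eps p_q|\simeq1+|q|^2$. Let $V$ contain only modes with $|q|\neq1$. The equations
\[
 p_{k_j}^2\alpha_j+\widehat{f'(U)}_{k_j}=0,\qquad (\eps p_q)^2\widehat V_q+\widehat{f'(U)}_q=0\quad(|q|\ne1)
\]
are smooth at $\eps=0$. At $(F,\lambda)=0$, the first three say that $\alpha\in\R^3$ is a critical point of $W$, and the others then determine $V$. The critical point $\alpha=\one$ is nondegenerate by \eqref{eq:sos}. The implicit function theorem and elliptic regularity give $U$.

At $\lambda=0$, $\Wcb(F)$ is the critical value of $\sum_j(k_j\cdot Fk_j)^2\alpha_j^2+W(\alpha)$. So $\alpha=\one+O(|F|^2)$ and $\Wcb=Q_0+O(|F|^4)$. Hence $t\mapsto\Wcb(tI)$ has a critical point $\kappa(\lambda)$ near $0$. By uniqueness, $\Wcb(RFR^T)=\Wcb(F)$ for every $R$ in the point group of $\Lambda$. Thus $D\Wcb(\kappa I)$ is a multiple of the identity (cf.\ \cite[\S5.1]{BBO19}). Its trace is zero, so it vanishes.
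\end{proof}

We will often use that, for smooth $z$ with $\nabla z\in L^2$ and any fixed centre of the cut-off $\zeta_R$,
\begin{equation}\label{eq:orth}
 \lim_{R\to\infty}\int\zeta_R\,Q_\lambda(\beta_{b'}^\lambda,\nabla z)=0 .
\end{equation}
To see this, test the equilibrium equation with $\zeta_R(z-c_R)$, where $c_R$ is the mean of $z$ over the annulus containing the support of $\nabla\zeta_R$. By Poincar\'e's inequality the integral is bounded by a constant times the $L^2$ norm of $\nabla z$ on that annulus.

Put $t_j=k_j^\perp\cdot x$, so that $t_1+t_2+t_3=0$. Let $\Omega_R$ be the regular hexagon $\{\max_j|t_j|<R\}$. All its chords parallel to $k_j$ have length comparable to $R$. For $R\ge2$ let $\Ac_R$ consist of those $A\in\Ac$ that equal $\Phi(w_b+c)$ outside $\Omega_R$ for some constant $c$. Put $m_R=\inf_{\Ac_R}\Ec$. Since $e_0\ge0$, $m_R$ is finite, and it is nonincreasing in $R$. We also write $\Omega_\infty=\R^2$, $\Ac_\infty=\Ac$ and $m_\infty=\Ec_*$.

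\begin{lemma}\label{lem:E}
\leavevmode
\begin{itemize}
\item[(a)] If $w$ is smooth and $\nabla w\in L^2\cap L^\infty$, then $\Pi_1w\in\Dc$, and $A_w-A_{\Pi_1w}$ is bounded in $H^1\cap L^\infty$ in terms of these norms.
\item[(b)] The limit \eqref{eq:Eren} exists. For a constant $c_0$,
\begin{align}
 \Ec(A_w+B)={}&c_0+\int\chi^2Q_0(\nabla w)-2\int(1-\chi^2)Q_0(\beta_b,\nabla w)\notag\\
 &+\int\Big[\sum_j\Big(|\partial_jB_j|^2-2\Re\big(\overline{B_j}\,\partial_j^2A_{w,j}\big)\Big)+W(A_w+B)\Big].\label{eq:Eformula}
\end{align}
\item[(c)] $\Ac$ and $\Ec$ are invariant under translations. If $A\in\Ac_R$, $2\le R\le\infty$, then $A(2\,\cdot)\in\Ac_R$ and
\begin{equation}\label{eq:derrick}
 \Ec(A(2\,\cdot))=\Ec(A)+K_0\log2-\tfrac34\int W(A).
\end{equation}
\item[(d)] $m_R\to\Ec_*$ as $R\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from $\|w-\Pi_1w\|_{H^1}\le C\|\nabla w\|$.

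For (b), use $\sum_j|\partial_jA_{w,j}|^2=\sum_j(\partial_j\chi)^2+\chi^2Q_0(\beta_b+\nabla w)$ and \eqref{eq:orth}. Integrate the term linear in $\partial_jB_j$ by parts, noting that $\nabla^2A_w\in H^1$. The computation only needs $\nabla w\in H^2$, and it gives the same limit for every fixed centre of $\zeta_R$.

For (c), note that $w_b(\cdot+a)-w_b$ is single-valued for large $|x|$ with gradient $O(|x|^{-2})$, and that $w_b(2\,\cdot)-w_b$ is constant. Now use (a) and a change of variables.

For (d), let $w_R=c_R+\zeta_R(w-c_R)$, with $c_R$ the mean of $w$ on $R<|x|<2R$. Then $\nabla w_R\to\nabla w$ in $H^2$, and $w_R=w$ on the support of $\zeta_{R/2}$. So $A_{w_R}+\zeta_{R/2}B$ lies in $\Ac_{2R}$, and its energy tends to $\Ec(A_w+B)$ by \eqref{eq:Eformula}.
\end{proof}

The embedding of $X_j$ in $L^2_{\rm loc}$ is not compact. The substitute is a simple case of compensated compactness \cite{Tar79}.

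\begin{lemma}\label{lem:prod}
Let $i\ne j$ and $\Omega=\Omega_4$.
\begin{itemize}
\item[(a)] $\|gh\|^2\le C\|g\|\,\|\partial_ig\|\,\|h\|\,\|\partial_jh\|$, and $\|gh\|_{L^2(\Omega)}\le C\|g\|_{X_i(\Omega)}\|h\|_{X_j(\Omega)}$.
\item[(b)] If $\widehat g=0$ on $D_M(0)$, then $|\int gh|\le CM^{-1}\|g\|_{X_i}\|h\|_{X_j}$.
\item[(c)] If $g_n\rightharpoonup g$ in $X_i(\Omega)$ and $h_n\rightharpoonup h$ in $X_j(\Omega)$, then $g_nh_n\rightharpoonup gh$ in $L^2(\Omega)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), bound $|g|$ by its supremum on the line or chord in direction $k_i$, and $|h|$ likewise in direction $k_j$. Apply the one-dimensional Sobolev inequality and integrate in the coordinates $(t_i,t_j)$. Part (b) follows from $|\xi|\le C(1+|k_i\cdot\xi|)(1+|k_j\cdot\xi|)$. For (c), multiply $g_n$ and $h_n$ by cut-offs. Then $\Pi_Mg_n$ converges strongly in $L^2_{\rm loc}$, and the rest contributes $O(1/M)$ by (b). This identifies the limit in the sense of distributions, and (a) gives the $L^2$ bound.
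\end{proof}

\subsection{Local rigidity}

Write $E(A;O)=\int_Oe_0(A)$. A \emph{rigid motion} is a map $r(x)=c+\omega x^\perp$. Since $\partial_j(k_j\cdot r)=0$, multiplication by $\Phi(r)$ preserves $e_0$ and the norm of $X$, however large $\omega$ is.

\begin{lemma}\label{lem:rigid}
There are $\delta_0,C>0$ such that, if $E(A;\Omega)\le\delta_0$, then either $\|A\|_{L^2(\Omega)}\le\frac12$, or there is a rigid motion $r$ with
\[
 \|\Phi(-r)A-\one\|_{X(\Omega)}^2\le C\,E(A;\Omega).
\]
\end{lemma}

\begin{proof}
All norms in this proof are taken on $\Omega$.

\emph{Compactness.} Suppose $E(A^n;\Omega)\to0$ and $\|A^n\|_{L^2}>\frac12$. We show that, along a subsequence, $\Phi(-r_n)A^n\to\one$ for some rigid motions $r_n$. The Fourier argument is familiar from linearity testing \cite{BCHKS}.

The sequence is bounded in $X$. Let $g_j^n(t_j)$ be the mean of $A_j^n$ over chords in direction $k_j$, extended by zero for $|t_j|\ge4$. Then $A_j^n-g_j^n\to0$ in $X_j$. Since $G_j(A^n)\to0$ in $L^2$, Lemma~\ref{lem:prod}(a) gives, for each $j$,
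\[
 \|A_j^n\|_{L^2}^2+o(1)=\int_\Omega g_1^n(t_1)g_2^n(t_2)g_3^n(t_3)\,dx=c\int_\R\widehat{g_1^n}\,\widehat{g_2^n}\,\widehat{g_3^n}\,d\omega .
\]
By Cauchy--Schwarz, $|\widehat{g_1^n}(\omega_n)|\ge c'>0$ for some $\omega_n$. Multiply each $A_j^n$ by $e^{-i\omega_nt_j}$, which is a multiplication by some $\Phi(r)$. A subsequence then has a weak limit $A\neq0$.

We have $\partial_jA_j=0$, and $G_j(A)=0$ by Lemma~\ref{lem:prod}(c). Hence $|A_1|=|A_2|=|A_3|\in\{0,1\}$ almost everywhere. This function is constant along two directions, so it equals $1$. On the other hand $\limsup\|A_j^n\|_{L^2}^2\le|\Omega|$, because $W$ is coercive and vanishes only where $|A_j|\le1$. Thus the convergence is strong.

Finally, $A_1(t_1)A_2(t_2)A_3(-t_1-t_2)=1$. Solving for one factor and averaging over the free variable shows that each factor is continuous. Their phases then solve Pexider's equation, so they are affine with a common slope. That is, $A=\Phi(r)$.

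\emph{A Korn inequality.} If real functions $\theta_j$ satisfy $\sum_j\int_\Omega\theta_j\,k_j\cdot r=0$ for all rigid $r$, then
\begin{equation}\label{eq:korn}
 \|\theta\|_{L^2}\le C\Big(\sum_j\|\partial_j\theta_j\|_{L^2}+\|\theta_1+\theta_2+\theta_3\|_{L^2}\Big).
\end{equation}
Otherwise there are $\theta^n$ of norm one for which the right side tends to $0$. A weak limit has the form $\theta_j=k_j\cdot z$ with $k_j\cdot\nabla z\,k_j=0$ for all $j$. So $z$ is rigid, and hence zero. By Lemma~\ref{lem:prod}(c), $\int\theta_i^n\theta_j^n\to0$ for $i\ne j$. Then $\|\sum_j\theta_j^n\|_{L^2}\to1$, a contradiction.

\emph{The estimate.} Choose $r$ to minimise $\|A-\Phi(r)\|_{L^2}$. This is possible because $\Phi(r)\rightharpoonup0$ as $|\omega|\to\infty$. Let $B=\Phi(-r)A-\one$. By the first step, $\|B\|_X$ is small if $\delta_0$ is small. By minimality, \eqref{eq:korn} applies to $\Im B$. We have
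\[
 G_j(\one+B)=\Re(B_j-B_{j+1}-B_{j+2})+i\Im(B_1+B_2+B_3)-\overline{B_{j+1}B_{j+2}} .
\]
The first terms form an invertible linear map of $\Re B$. So \eqref{eq:sos}, \eqref{eq:korn} and Lemma~\ref{lem:prod}(a) give $\|B\|_X\le CE(A;\Omega)^{1/2}+C\|B\|_X^2$. The last term can be absorbed.
\end{proof}

A \emph{cell} is a set $p+\Omega$ with $p\in\Z^2$. A cell with energy at most $\delta_0$ is \emph{molten} in the first case of the lemma and \emph{crystalline} in the second. For small $\delta_0$, cells with neighbouring centres cannot be of different types.

We need one elementary fact. If $z:D_1(x)\to\R^2/\Lambda$ is smooth and $\theta$ is small, then
\begin{equation}\label{eq:close}
 \|\nabla^2z\|_{L^\infty}+\|\Phi(z)-\one\|_{L^2}\le\theta\quad\Longrightarrow\quad z\text{ has a lift with }\|z\|_{C^1}\le C\theta .
\end{equation}
Indeed, Taylor's formula reduces this to affine $z$. In that case the mean of $\Phi(z)$ is close to $\one$ only if $z$ is close to a point of $\Lambda$, and there we can linearise.

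\begin{lemma}\label{lem:patch}
Let $\delta_0$ be small and $O$ open. Suppose that all cells with centre within distance $2$ of $O$ are crystalline. Then there is a smooth $z:O\to\R^2/\Lambda$ such that $B=\Phi(-z)A-\one$ satisfies, for all $x\in O$,
\[
 \sup_{D_1(x)\cap O}\big(|\nabla^sz|^2+|\nabla^2z|^2\big)+\|B\|_{X(D_1(x)\cap O)}^2\le C\,E(A;D_7(x)).
\]
\end{lemma}

\begin{proof}
Let $r_p$ be the rigid motion of the cell $p+\Omega$. If $|p-x|<2$, then $D_1(x)\subset p+\Omega\subset D_7(x)$. By \eqref{eq:close}, for two such centres $r_p-r_{p'}$ has a lift of size $CE(A;D_7(x))^{1/2}$ in $C^1(D_1(x))$, and this lift is also $O(\delta_0^{1/2})$. Take a partition of unity $\varphi_p=\varphi_0(\cdot-p)$ supported in the discs $D_1(p)$. Using the small lifts, set $z=r_{p'}+\sum_p\varphi_p(r_p-r_{p'})$. This does not depend on $p'$. The estimate follows from Lemma~\ref{lem:rigid}, since $\partial_jB_j$ involves $\nabla z$ only through $\nabla^sz$.
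\end{proof}

\subsection{Compactness of the defect core}

\begin{lemma}\label{lem:regular}
There is $C_0$ with the following property. Let $2\le R\le\infty$, with $m_R$ finite. If $A\in\Ac_R$ and $\Ec(A)\le m_R+\gamma$, $\gamma\le1$, then some $A'\in\Ac_R$ satisfies $\Ec(A')\le\Ec(A)$, $\|A'-A\|^2\le C_0\gamma$, and
\begin{equation}\label{eq:regular}
 |A'_j|\le2,\qquad \int\Big(W(A')+\sum_j|\partial_jA'_j|^4\Big)\le C_0 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\rho_j=|A_j|$. For $\rho_1\ge2$,
\[
 \partial W/\partial\rho_1\ge15\rho_1-45\rho_2\rho_3+12\rho_1(\rho_2^2+\rho_3^2)\ge15\rho_1 .
\]
Let $A^T$ be obtained by projecting each component onto the disc of radius $2$. Then $\Ec(A^T)\le\Ec(A)-\frac{15}{2}\|A-A^T\|^2$.

Since $f''$ is bounded below, $W+L|\cdot|^2$ is convex for some $L\ge1$. By \eqref{eq:Eformula} and the direct method, $\Ec(A')+L\|A'-A^T\|^2$ has a minimiser among those $A'$ for which $A'-A^T\in X\cap L^4$ vanishes outside $\Omega_R$. Projecting again shows $|A_j'|\le2$. Comparison with $A^T$ gives $\Ec(A')\le\Ec(A)$ and $L\|A'-A^T\|^2\le\gamma$.

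Next, \eqref{eq:derrick} and $\Ec(A'(2\,\cdot))\ge m_R$ give $\frac34\int W(A')\le K_0\log2+1$. In $\Omega_R$ we have
\[
 \partial_j^2A_j'=\partial_{\bar A_j}W(A')+L(A_j'-A_j^T).
\]
As $W\ge0$, we have $|\nabla W|^2\le CW$ on bounded sets. So the right side is bounded in $L^2$. On a chord of length $\ell$ we use the Gagliardo--Nirenberg inequality
\[
 \int|g'|^4\le C\|g\|_\infty^2\int|g''|^2+C\ell^{-3}\|g\|_\infty^4 .
\]
Integrating over the chords bounds $\int_{\Omega_R}|\partial_jA_j'|^4$. Outside $\Omega_R$ we have $|\nabla A'|\le C/|x|$.
\end{proof}

\begin{proposition}\label{prop:core}
Let $A^n\in\Ac$ satisfy \eqref{eq:regular}, with $\Ec(A^n)$ bounded above. Then, along a subsequence, $\Ec(A^n)$ is bounded below, and $A^n$ has a translate $A_{w_n}+B^n$ with $w_n\in\Dc$ and $\|\nabla w_n\|+\|B^n\|_X+\|B^n\|_\infty$ bounded.
\end{proposition}

\begin{proof}
We drop the index $n$. Constants $C$ may depend on the subsequence but not on $n$. Let $\tau>0$ be a small universal number.

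\emph{Burgers vectors.} By \eqref{eq:regular}, the energy of every cell is bounded, and only boundedly many cells have energy above $\tau$. Along a subsequence, their centres lie within distance $\rho-3$ of points $a_1,\dots,a_J$. Here $J\geq1$ and $\rho$ are fixed, and the mutual distances of the $a_i$ tend to infinity. Let $O$ be the complement of the closed discs $\overline{D_\rho(a_i)}$.

Very distant cells are crystalline because $A\in\Ac$. By connectedness, so are all cells with centre within distance $2$ of $O$. Lemma~\ref{lem:patch} gives $z:O\to\R^2/\Lambda$. Let $b_i\in\Lambda$ be its period around $a_i$. Since $|\nabla^2z|\le C$, the $b_i$ are bounded, and we may assume that they do not depend on $n$. Write $A=A_w+B'$ and apply \eqref{eq:close} to $z-w_b-w$ near infinity. This gives $\sum_ib_i=b$, and $\nabla z\to0$ at infinity.

\emph{Removing the singular field.} Let $w^*=\sum_iw_{b_i}(\cdot-a_i)$ and $\beta^*=\nabla w^*$. Enlarge $\rho$ so that $|\beta^*|+|\nabla\beta^*|\le\tau$ within distance $7$ of $O$. Lemma~\ref{lem:patch} then applies to $\tilde A=\Phi(-w^*)A$ and gives
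\[
 A=\Phi(w^*+\tilde z)(\one+B)\qquad\text{in }O.
\]
By \eqref{eq:close}, $\tilde z$ is uniformly close to $z-w^*$, and $\nabla\tilde z\to0$ at infinity. So all periods of $\tilde z$ vanish, and we may regard it as $\R^2$-valued.

On $\rho<|x-a_i|<\rho+1$, the map $\tilde z$ differs from a rigid motion by a term that is bounded in $C^2$. Cutting off this term extends $\tilde z$ to $\R^2$ with $|\nabla^s\tilde z|+|\nabla^2\tilde z|\le C$. We replace $\rho$ by $\rho+1$ and put
\[
 \chi^*=\prod_i\chi\big((\cdot-a_i)/\rho\big),\qquad \mathcal I=\int\chi^*e_0(\tilde A).
\]
This integral is finite because $\beta^*-\beta_b=O(|x|^{-2})$. Summing the estimates of Lemma~\ref{lem:patch} and using Korn's inequality on $\R^2$, we get
\begin{equation}\label{eq:relative}
 \|\nabla\tilde z\|^2+\|B\|_{X(O)}^2\le C_1\mathcal I+C
\end{equation}
with a universal $C_1$.

\emph{Lower bound.} Let $s_j=k_j\cdot\beta^*k_j$ and $\tilde s_j=k_j\cdot\nabla\tilde z\,k_j$. In $O$,
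\[
 |\partial_jA_j|^2=|\partial_j\tilde A_j|^2+(s_j^2+2s_j\tilde s_j)|1+B_j|^2+2s_j\Im\big((1+\overline{B_j})\partial_jB_j\big).
\]
Sum over $j$ and integrate against $\zeta_R\chi^*$. Note that $|B_j|\le3$.
\begin{itemize}
\item The term $\sum_js_j\tilde s_j=Q_0(\beta^*,\nabla\tilde z)$ contributes $O(1)$. This follows from \eqref{eq:orth}, because $\beta^*$ is locally integrable and $\nabla^s\tilde z$ is bounded.
\item The terms bounded by $Cs_j^2|B_j|$ contribute at most $C\|B\|_{L^2(O)}$. So do the terms $s_j\Im\partial_jB_j$, after an integration by parts.
\item The terms bounded by $C|s_j||B_j|(|\tilde s_j|+|\partial_jB_j|)$ contribute at most $\frac14\mathcal I+C$, by \eqref{eq:relative}, if $\tau$ is small.
\end{itemize}
Since $e_0\ge0$, it follows that
\[
 \Ec(A)\ge\tfrac12\mathcal I+\mathcal R-C,\qquad \mathcal R=\lim_{R\to\infty}\Big(\int\zeta_R\chi^*Q_0(\beta^*)-K_0\log R\Big).
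\]

\emph{Frank's rule.} For $i\ne l$, split the integral of the cross term at $|x-a_i|=2|a_i-a_l|$. The inner part is $O(1)$ by scaling. In the outer part, replacing $a_l$ by $a_i$ costs $O(1)$. Thus \eqref{eq:K} gives
\[
 4\pi\mathcal R=-\sum_{i\ne l}b_i\cdot b_l\log|a_i-a_l|+O(1).
\]
Call two of the points $r$-equivalent if a chain of the points with steps at most $r$ joins them. The least such $r$ lies between $|a_i-a_l|/J$ and $|a_i-a_l|$. Let $b_S$ be the sum of the $b_i$ over a class $S$. Then
\[
 4\pi\mathcal R=\int_1^\infty\Big(\sum_{r\text{-classes }S}|b_S|^2-|b|^2\Big)\frac{dr}{r}+O(1).
\]
The $b_S$ lie in $\Lambda$ and sum to the shortest vector $b$. So the bracket is nonnegative, and $\Ec(A)\ge\frac12\mathcal I-C$. If two of the $b_i$ were nonzero, the bracket would be at least $|b|^2$ for $r<\min_{i\neq l}|a_i-a_l|$, and $\Ec(A)$ would tend to infinity.

Hence exactly one $b_i$ is nonzero, it equals $b$, and $\mathcal I$ is bounded. Translate this $a_i$ to the origin, so that $w^*=w_b$. By \eqref{eq:relative} and the bound on $\nabla^2\tilde z$, the gradient $\nabla\tilde z$ is bounded in $L^2\cap L^\infty$. Also $A-A_{\tilde z}$ is bounded in $X\cap L^\infty$: in $O$ by \eqref{eq:relative}, and in the $J$ discs by \eqref{eq:regular}. Lemma~\ref{lem:E}(a) completes the proof.
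\end{proof}

Next we show that no second crystal forms.

\begin{proposition}\label{prop:tail}
Suppose $\Ec(A_{w_n}+B^n)\to\Ec_*>-\infty$, with $\|\nabla w_n\|+\|B^n\|_X+\|B^n\|_\infty$ bounded. If $M_n\to\infty$, then $\|(1-\Pi_{M_n})B^n\|\to0$.
\end{proposition}

\begin{proof}
By the pigeonhole principle there are $N=N_n\to\infty$ with $N^2\le M_n$ and $(\Pi_{N^2}-\Pi_N)B^n\to0$ in $X$. Put
\[
 a=A_{w_n}+\Pi_NB^n,\qquad H=(1-\Pi_{N^2})B^n .
\]
Both are bounded in $L^\infty$, and $|\nabla a|\le CN$. By \eqref{eq:Eformula}, $\Ec(a+H)\to\Ec_*$.

Let $g$ be a polynomial in $a$ and $\bar a$, and let $i\ne j$. By Lemma~\ref{lem:prod}(b) with $M=N^2$, the integrals of
\[
 gH_iH_j,\qquad gH_i\overline{H_j},\qquad gH_i|H_j|^2
\]
are $O(1/N)$. So is the integral of $gH_i$ if the polynomial vanishes on $\Phi(\R^2)$, because then $\|g\|_{H^1}\le CN$. We call these terms and their conjugates \emph{null}. Now
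\[
 G_j(a+H)=G_j(a)+G_j(H)-\overline{a_{j+1}H_{j+2}}-\overline{a_{j+2}H_{j+1}},
\]
and all six cross terms in the squared modulus of this sum are null. The second sum in \eqref{eq:sos} is convex in the variables $|A_j|^2$, so we bound it below by its tangent at $a$. Modulo null terms we obtain
\[
 W(a+H)\ge W(a)+\tfrac{15}{2}\sum_j|G_j(H)|^2+\sum_j\big(3|a_j|^2+6|a_{j+1}|^2+6|a_{j+2}|^2\big)|H_j|^2 .
\]
The spectra of $H$ and $\Pi_NB^n$ are disjoint, and $\int\overline{H_j}\,\partial_j^2A_{w_n,j}\to0$. Hence \eqref{eq:Eformula} gives
\[
 \Ec(a+H)\ge\Ec(a)+\sum_j\|\partial_jH_j\|^2+\tfrac{15}{2}\sum_j\|G_j(H)\|^2-o(1).
\]
Since $\Ec(a)\ge\Ec_*$, both sums tend to zero. By Lemma~\ref{lem:prod}(a), $\|H_{j+1}H_{j+2}\|\to0$. Therefore $\|H_j\|\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
(a) Apply Lemma~\ref{lem:regular} with $R=n$ and $\gamma=1$. Proposition~\ref{prop:core} shows that the nonincreasing sequence $m_n$ is bounded below. Now use Lemma~\ref{lem:E}(d).

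(b) By Proposition~\ref{prop:core} there is $C_*$ such that every $A'\in\Ac$ satisfying \eqref{eq:regular} and $\Ec(A')\le\Ec_*+1$ has a translate $A_w+B$ with $\|\nabla w\|+\|B\|_X+\|B\|_\infty\le C_*-1$. By Proposition~\ref{prop:tail}, $\|(1-\Pi_M)B\|\le\delta/2$ if $M$ is large and $\Ec(A')-\Ec_*$ is small. Lemma~\ref{lem:regular} with $R=\infty$ transfers these $L^2$ bounds to $A$ with an error $(C_0\gamma)^{1/2}$.

(c) Take a minimising sequence with the bounds in the proof of (b). Reduce $w_n(0)$ modulo $\Lambda$. Along a subsequence, $w_n$ converges locally smoothly and $B^n$ converges weakly in $X$. By Proposition~\ref{prop:tail}, $B^n$ also converges strongly in $L^2_{\rm loc}$. For $\varphi\in C_c^\infty$, the inequality $\int(e_0(A^n+\varphi)-e_0(A^n))\ge-o(1)$ passes to the limit.
\end{proof}

\subsection{Energy and residual of the predictor}

From now on $o(1)$ refers to $\lambda\to0$ with $\eps>0$. It is uniform for $w\in\Dc$ with $\|\nabla w\|$ bounded. Define
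\[
 \Fc(u)=\lim_{R\to\infty}\Big(\int\zeta_R\,e(u)-K_\lambda\log R\Big).
\]
The field $d=\chi(2\,\cdot)(w_b^\lambda-w_b)$ is single-valued, and $|\nabla^kd|\le o(1)(1+|x|)^{-k}$ for $k\ge1$. We absorb it into the carrier waves by setting
\[
 \vartheta_q=q\cdot(x/\eps_*+d),\qquad TA=2\Re\sum_jA_je^{i\vartheta_{k_j}} .
\]
All derivatives of $\vartheta_q-q\cdot x/\eps$ are uniformly $o(1)$. By Proposition~\ref{prop:crystal},
\begin{equation}\label{eq:Z}
 u_w=TA_w+\chi Z(y,F),
\end{equation}
where $Z$ is periodic in $y$ and affine in $F$, with coefficients that are $o(1)$ in every $C^k$.

\begin{lemma}\label{lem:pred}
\leavevmode
\begin{itemize}
\item[(a)] The residual $\mathcal G_w=P^2u_w+f'(u_w)$ equals $\sum_{q\in\Lambda^*,|q|\le3}g_qe^{i\vartheta_q}+o(1)$ in $L^2$. The $g_q$ are bounded in $H^1$, and $g_{k_j}=-\partial_j^2A_{w,j}+\partial_{\bar A_j}W(A_w)$.
\item[(b)] $\Fc(u_w)=\Ec(A_w)+o(1)$.
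\item[(c)] For $v\in H^2$, the limit $\Fc(u_w+v)$ exists and does not depend on the centre of $\zeta_R$. Moreover
\begin{equation}\label{eq:Fformula}
 \Fc(u_w+v)=\Fc(u_w)+\int\Big[\mathcal G_wv+\tfrac12(Pv)^2+f(u_w+v)-f(u_w)-f'(u_w)v\Big].
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
With $y$ and $F$ as in \eqref{eq:pred} and $F_\kappa=\kappa I+F$, direct differentiation gives
\begin{equation}\label{eq:Pmode}
 P(ge^{iq\cdot y})=e^{iq\cdot y}\Big[p_q(F_\kappa)g+i(q+\eps F_\kappa^Tq)\cdot\nabla g+\tfrac\eps2\big(\Delta g+ig\,q\cdot\operatorname{div}F\big)\Big].
\end{equation}
Only the $p_q$ with $|q|\ne1$ are singular at $\eps=0$. They are of order $1/\eps$, while these modes of $U_0$ and $U_1$ carry a factor $\eps^2$. Hence
\[
 \mathcal G_w=\sum_qR_qe^{iq\cdot y},\qquad e(u_w)=\sum_qL_qe^{iq\cdot y},
\]
where $R_q$ and $L_q$ are polynomials in $\chi$, $F$ and their derivatives. Their coefficients are smooth in $\lambda$ up to $\lambda=0$ and decay rapidly in $q$. At $\lambda=0$ only modes $|q|\le3$ occur in $\mathcal G_w$, the product $R_{k_j}e^{ik_j\cdot(w_b+w)}$ is the function $g_{k_j}$ in (a), and $L_0=e_0(A_w)$.

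If $\chi=1$ and $F$ is constant, \eqref{eq:Pmode} reduces to the operator in the proof of Proposition~\ref{prop:crystal}. Moreover $U_0+U_1:F$ differs from the critical point $U(\cdot\,;F_\kappa)$ by $O(|F|^2)$. Therefore, for $|x|\ge2$ and up to terms containing a derivative of $F$,
\begin{equation}\label{eq:cancel}
 R_q=O(|F|^2),\qquad L_0=Q_\lambda(F)+O(|F|^3).
\end{equation}
Here we used $D\Wcb(\kappa I)=0$. Every monomial of $R_q$ is thus bounded in $H^1$ and continuous in $\lambda$. This proves (a).

For (b), expand $F=\beta_b^\lambda+\nabla w$. Each monomial of $L_q$ becomes a sum of terms
\[
 g\prod_{l=1}^r\nabla^{n_l}w,\qquad n_l\ge1,\qquad |\nabla^kg|\le C_k(1+|x|)^{-s-k}\quad(k\geq0),
\]
with integers $r,s\ge0$. Such a term is integrable if $r\ge2$, or $r=1$ and $s\ge2$, or $s\ge3$.

\emph{The mode $q=0$.} By \eqref{eq:cancel}, the remaining terms in $|x|\ge2$ are as follows.
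\begin{itemize}
\item $Q_\lambda(\beta_b^\lambda)$, which gives $K_\lambda\log R$ plus a constant.
\item $2Q_\lambda(\beta_b^\lambda,\nabla w)$, which reduces to an integral over a bounded set by \eqref{eq:orth}.
\item Constant multiples of components of $\nabla\beta_b^\lambda$, $\nabla^nw$ and $\beta_b^\lambda\otimes\nabla^nw$ with $n\ge2$. These converge after one integration by parts, because $\int\nabla\zeta_R\otimes\beta_b^\lambda$ is independent of $R$ and $\nabla\zeta_R\rightharpoonup0$ in $L^2$.
\end{itemize}
Each limit is independent of the centre of $\zeta_R$ and continuous in $\lambda$, uniformly in $w$. So this mode contributes $\Ec(A_w)+o(1)$.

\emph{The modes $q\ne0$.} Write $e^{iq\cdot y}=e^{iq\cdot x/\eps_*}\phi$, so that $\nabla\phi=i\phi F^Tq$. Now $g$ vanishes on $D_1(0)$. We claim that
\[
 \int e^{iq\cdot x/\eps_*}\phi\,\zeta_R\,g\prod_{l=1}^r\nabla^{n_l}w
\]
converges as $R\to\infty$ to a limit of size $O(\eps|q|^C)$, independent of the centre. For $r\ge2$, integrate by parts once against the exponential. For $r=1$, the spectrum of $e^{iq\cdot x/\eps_*}\nabla^{n_1}w$ lies near $q/\eps_*$, so this function equals $\Delta h$ with $\|h\|\le C\eps^2$. The claim follows because $\Delta(\phi\zeta_Rg)$ is bounded in $L^2$ and converges weakly to $\Delta(\phi g)$. For $r=0$, an integration by parts gives $O(\eps)$ times terms with $r=1$ and terms with $s$ raised by one. Here $\zeta_R$ is regarded as part of $g$, with uniform bounds. After three steps, dominated convergence applies. Summing over $q$ proves (b).

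For (c), move $P$ from $v$ to $\zeta_RPu_w$ in the term linear in $v$. The commutator $[P,\zeta_R]Pu_w$ is bounded in $L^2$ and its support moves to infinity. So it does not contribute in the limit.
\end{proof}

\subsection{Waves of other orientations}

Let $\|h\|_Y^2=\|h\|^2+\|Ph\|^2$, and let $\sigma(\xi)=(1-\eps^2|\xi|^2)/2\eps$ be the symbol of $P$. The next estimates are of the usual transversal kind.

\begin{lemma}\label{lem:circle}
The following hold for real $h\in H^2$, with constants independent of $\eps\le1$.
\begin{itemize}
\item[(a)] $|\int h^3|\le C_2\|h\|\,\|h\|_Y^2$.
\item[(b)] Let $M\ge1$ with $\eps M$ small, and suppose that $\widehat h=0$ on the six discs $D_M(\pm k_j/\eps)$. Then, for $q\in\Lambda^*$,
\[
 \Big|\int ge^{iq\cdot x/\eps}h\Big|\le\frac CM\|g\|_{H^1}\|h\|_Y,\qquad
 \Big|\int ge^{\pm ik_j\cdot x/\eps}h^2\Big|\le\frac CM\|g\|_{W^{1,\infty}}\|h\|_Y^2 .
\]
\end{itemize}
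\end{lemma}

\begin{proof}
(a) Split $h=h_1+h_2$, where $\widehat{h_1}$ is the restriction of $\widehat h$ to the annulus $0.9<\eps|\xi|<1.1$. Then $\|h_2\|\le C\eps\|h\|_Y$, and
\[
 \|h_l\|_{L^4}^2\le C\|h_l\|\,\|\nabla h_l\|\le C\eps^{-1}\|h\|\,\|h\|_Y\qquad(l=1,2).
\]
This handles every term containing $h_2$. If $\xi$, $\xi'$ and $\xi'-\xi$ lie in the annulus, they form a nearly equilateral triangle. For fixed $\xi'$, the map $\xi\mapsto(\sigma(\xi),\sigma(\xi'-\xi))$ is then at most two-to-one, with Jacobian bounded below. So the integral of $(1+\sigma(\xi)^2)^{-1}(1+\sigma(\xi'-\xi)^2)^{-1}$ over these $\xi$ is bounded. By Cauchy--Schwarz, the $L^2$ norm of $\widehat{h_1}*\widehat{h_1}$ on the annulus is at most $C\|h\|_Y^2$. This bounds $\int h_1^3$.

(b) On the support of $\widehat h$ we have $|\xi+q/\eps|+|\sigma(\xi)|\ge cM$. This gives the first bound.

For the second it suffices to treat $+k_1$. Fix a small $c>0$. Replacing $g$ by $\Pi_{cM}g$ causes an admissible error. So does removing the part of $h$ on which $|\sigma|>cM$, whose norm is at most $C\|h\|_Y/M$. What remains involves frequencies $\xi,\xi'$ of $h$ with
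\[
 |\sigma(\xi)|,\ |\sigma(\xi')|\le cM,\qquad |\xi+\xi'+k_1/\eps|\le2cM .
\]
Then $\eps\xi$ lies within $4c\eps M$ of the two unit circles centred at $0$ and $-k_1$. These cross transversally at $k_2$ and $k_3$. For small $c$, this puts $\xi$ in one of the six discs, so the remaining integral is zero.
\end{proof}

Fix $\delta_1=1/(15C_2)$.

\begin{lemma}\label{lem:split}
Let $\|\nabla w\|$ and $\|h\|_Y$ be bounded, and let $\|B\|_{H^4}\le L$. Suppose that $\|h\|\le\delta_1$ and $\widehat h=0$ on the discs $D_M(\pm k_j/\eps)$. Then, for fixed $L$ and $M$,
\begin{align*}
 \Fc(u_w+TB)&=\Ec(A_w+B)+o(1),\\
 \Fc(u_w+TB+h)&\ge\Ec(A_w+B)+\tfrac14\|h\|_Y^2-C(L)/M-o(1).
\end{align*}
\end{lemma}

\begin{proof}
As in \eqref{eq:Pmode}, $PTB=T(i\partial_jB_j)_j+o(1)$ and $P^2TB=-T(\partial_j^2B_j)_j+o(1)$ in $L^2$. Insert $v=TB$ in \eqref{eq:Fformula} and use \eqref{eq:Z} and Lemma~\ref{lem:pred}(a). Up to $o(1)$ in $L^1$, the integrand is a finite sum of waves $e^{i\vartheta_q}$ with amplitudes bounded in $W^{1,1}$. The terms with $q\ne0$ contribute $O(\eps)$. The term with $q=0$ contributes $\Ec(A_w+B)-\Ec(A_w)$, by \eqref{eq:Eformula}. With Lemma~\ref{lem:pred}(b), this gives the first claim.

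Let $\bar u=u_w+TB$. Since $u^4$ is convex, for small $\eta$ we have
\[
 \Fc(\bar u+h)-\Fc(\bar u)\ge\int\big(P^2\bar u+f'(\bar u)\big)h+\tfrac12\|h\|_Y^2-\tfrac{45}{4}\int\bar uh^2-\tfrac{15}{4}\int h^3 .
\]
Up to $o(1)$ in $L^2$, the residual $P^2\bar u+f'(\bar u)$ is a finite sum of waves $e^{iq\cdot x/\eps}$ with amplitudes bounded by $C(L)$ in $H^1$. Up to $o(1)$ in $L^\infty$, $\bar u$ is a sum of the six waves $e^{\pm ik_j\cdot x/\eps}$ with amplitudes bounded by $C(L)$ in $W^{1,\infty}$. Lemma~\ref{lem:circle}(b) bounds these two integrals by $C(L)/M+o(1)$. By Lemma~\ref{lem:circle}(a) and the choice of $\delta_1$, the cubic term is at most $\frac14\|h\|_Y^2$.
\end{proof}

\subsection{Proof of the main theorem}

For small $\eps M$, let $S_M$ be the multiplier with symbol $\sum_{j,\pm}\zeta_M(\xi\mp k_j/\eps)$. These operators are uniformly bounded on every $L^p$.

Apply Theorem~\ref{thm:amp}(b) with $\delta=\delta_1/20$, and call the resulting frequency $M_0$. If $B$ satisfies \eqref{eq:tight}, then $\|\Pi_{M_0}B\|_{H^1}\le C(1+M_0)C_*$. Hence we can fix $M_1$ so large that, for small $\lambda$,
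\begin{equation}\label{eq:margin}
 \eqref{eq:tight}\quad\Longrightarrow\quad\|\nabla w\|+\|TB\|\le4C_*,\qquad\|(1-S_{M_1})TB\|\le\delta_1/4 .
\end{equation}
The same holds for the operator $T^a$ defined with the shifted phases $\vartheta_q(\cdot+a)$. For $t\in\{\frac12,1\}$ let
\[
 \Nc_t=\big\{u_w+v:\ w\in\Dc,\ v\in H^2,\ \|\nabla w\|+\|v\|\le10tC_*,\ \|(1-S_{M_1})v\|\le t\delta_1\big\}.
\]
Since $f(u_w+v)-f(u_w)-f'(u_w)v\ge\frac18v^4-Cv^2$, Lemma~\ref{lem:pred} gives
\begin{equation}\label{eq:coercive}
 \Fc(u_w+v)\ge\tfrac12\|Pv\|^2+\tfrac18\|v\|_{L^4}^4-C\qquad\text{on }\Nc_1 .
\end{equation}

\begin{proposition}\label{prop:interior}
There is $\gamma_0>0$ such that, for small $\lambda$, every $u\in\Nc_1$ with $\Fc(u)\le\Ec_*+\gamma_0$ has a translate in $\Nc_{1/2}$.
\end{proposition}

\begin{proof}
It suffices to consider $\lambda_n\to0$ and $u=u_w+v\in\Nc_1$ with $\Fc(u)\le\Ec_*+o(1)$, and to find the translate for large $n$. We drop the index $n$. By \eqref{eq:coercive}, $v$ is bounded in $Y\cap L^4$.

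\emph{Reduction to amplitudes.} For fixed $N$ we have $S_Nv=TB$, where
\[
 B_j=e^{i(k_j\cdot x/\eps-\vartheta_{k_j})}\,\Pi_N\big(ve^{-ik_j\cdot x/\eps}\big).
\]
Thus $\|B\|\le C$ and $\|B\|_{H^4}\le L(N)$. Choose $N_1\ge M_1$ and $N_{l+1}\ge4N_l$ so that $C(L(N_l))/N_{l+1}\le1/l$, with the constant from Lemma~\ref{lem:split}. The pieces $v_l=(S_{N_{l+1}}-S_{N_l})v$, taken while $\eps N_{l+1}$ is small, satisfy
\[
 \sum_l\|v_l\|_Y^2\le C,\qquad\sum_l\|v_l\|_{L^4}^4\le C .
\]
The second bound follows by interpolating between $L^2\to\ell^2L^2$ and $L^\infty\to\ell^\infty L^\infty$.

We can therefore choose $l=l_n\to\infty$ with $v_l\to0$ in $Y\cap L^4$, and so slowly that the $o(1)$ terms in Lemma~\ref{lem:split} still tend to zero. Write
\[
 v=TB+v_l+h,\qquad TB=S_{N_l}v,\qquad h=(1-S_{N_{l+1}})v .
\]
Then $\|h\|\le\delta_1$. By \eqref{eq:Fformula}, deleting $v_l$ changes $\Fc$ by $o(1)$. So Lemma~\ref{lem:split} gives
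\[
 \Ec_*+o(1)\ge\Ec(A_w+B)+\tfrac14\|h\|_Y^2 .
\]
Hence $v=TB+o(1)$ in $L^2$, and $\Ec(A_w+B)\to\Ec_*$. By Theorem~\ref{thm:amp}(b), for large $n$ there is $a\in\R^2$ with
\[
 (A_w+B)(\cdot+a)=A_{w'}+B',
\]
where $(w',B')$ satisfies \eqref{eq:tight}.

\emph{The shift is bounded.} The difference $A_w(\cdot+a)-A_{w'}=B'-B(\cdot+a)$ is bounded in $L^2$ and uniformly Lipschitz. Take $j$ with $k_j\cdot b\ne0$. On each circle $|x|=r$ with $2\le r\le|a|-2$, the $j$th components of $A_w(\cdot+a)$ and $A_{w'}$ are unimodular and have different winding numbers. So they are antipodal somewhere on it. The squared $L^2$ norm of the difference is therefore at least $c|a|-C$, and $a$ is bounded.

\emph{Recentring the predictor.} Let $d_a=d(\cdot+a)-d$. Both $\nabla d_a$ and $(1-\Pi_1)d_a$ are $o(1)$ in every $H^k$. Put
\[
 w''=w'+a/\eps_*+\Pi_1d_a\in\Dc,
\]
and let $y'',F''$ be the corresponding fields in \eqref{eq:pred}. Then $\|\nabla w''-\nabla w'\|=o(1)$, and $TA_{w''}=T^aA_{w'}+o(1)$ in $L^2$. By \eqref{eq:Z},
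\[
 u(\cdot+a)-u_{w''}=T^aB'+\big[\chi Z(y,F)\big](\cdot+a)-\chi Z(y'',F'')+o(1)\qquad\text{in }L^2 .
\]
Outside a bounded set,
\[
 \operatorname{dist}\big(y(\cdot+a)-y'',\Lambda\big)\le C|A_w(\cdot+a)-A_{w'}|+|(1-\Pi_1)d_a| .
\]
This is bounded in $L^2$, and so are $F(\cdot+a)-F''$ and its derivatives. Since $Z$ is $o(1)$ in $C^1$ on bounded sets, the two $Z$ terms differ by $o(1)$ in $L^2$. The same bounds show that $u_w(\cdot+a)-u_{w''}\in H^2$. Thus $u(\cdot+a)=u_{w''}+v''$ with $v''\in H^2$ and $v''=T^aB'+o(1)$ in $L^2$. By \eqref{eq:margin}, $u(\cdot+a)\in\Nc_{1/2}$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $A_w+B$ satisfying \eqref{eq:tight} with energy below $\Ec_*+\gamma_0/2$. Replacing $B$ by $\Pi_NB$ for large $N$, we may assume that $B\in H^4$. By \eqref{eq:margin}, \eqref{eq:coercive} and Lemma~\ref{lem:split},
\[
 -\infty<\inf_{\Nc_1}\Fc<\Ec_*+\gamma_0
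\]
for all small $\lambda$. Fix such a $\lambda$. By Lemma~\ref{lem:pred}(c), $\Fc$ is invariant under translations. So Proposition~\ref{prop:interior} provides a minimising sequence $u_n=u_{w_n}+v_n$ for $\Nc_1$ that lies in $\Nc_{1/2}$.

Reduce $w_n(0)$ modulo $\Lambda$. Along a subsequence, $w_n\to w\in\Dc$ locally smoothly, and $v_n\rightharpoonup v$ in $H^2$ by \eqref{eq:coercive}. Let $u=u_w+v$ and $r_0=\min(5C_*,\delta_1/2)$. If $\varphi\in C_c^\infty$ and $\|\varphi\|\le r_0$, then $u_n+\varphi\in\Nc_1$. Therefore
\[
 \liminf_{n\to\infty}\int\Big[Pu_n\,P\varphi+\tfrac12(P\varphi)^2+f(u_n+\varphi)-f(u_n)\Big]\ge0 .
\]
As $u_n\to u$ locally uniformly and weakly in $H^2_{\rm loc}$, this gives (b). Hence $u$ solves \eqref{eq:scaled}, and it is smooth by elliptic regularity. Part (a) holds because $v\in H^2$ and $F$ vanish at infinity. Part (c) is Lemma~\ref{lem:pred}(c).
\end{proof}

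\end{document}
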